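\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\usepackage[top=3cm,bottom=4cm,right=2.5cm,left=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sg}{\Sigma}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\p}{\partial}
\newcommand{\rd}{\,{\rm d}}

\begin{document}

\title[Entire anisotropic minimal graphs]{Finite dimensionality of entire anisotropic minimal graphs in dimension four}
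\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The anisotropic Bernstein theorem first fails in dimension four. We prove that, for every smooth elliptic integrand, the solutions of the anisotropic minimal surface equation on $\R^4$, or on $\R^4_+$ with free boundary, still form a finite-dimensional set: they are all determined by their values at one finite set of points. No growth condition is imposed. More generally, the space of all entire minimizers in $\R^4$, in $\R^5$, or in a half-space of either, singular ones included, has finite box-counting dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a smooth elliptic integrand on $\R^{n+1}$. By this we mean that $F$ is positively one-homogeneous, smooth and positive away from the origin, and that $\bar D^2F(\nu)$ is positive definite on $\nu^\perp$ for each unit vector $\nu$. We do not assume that $F$ is even. Put $f(y)=F(-y,1)$. The graph of $u:\Omega\to\R$ is critical for the anisotropic area $\int F(\nu)\rd\cH^n$ when $u$ solves the \emph{anisotropic minimal surface equation}
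\begin{equation}\label{AMSE}
\dv\big(Df(Du)\big)=0\quad\text{in }\Omega .
\end{equation}
We take $\Omega=\R^n$ or $\Omega=\R^n_+=\{x_1>0\}$. In the second case we add the \emph{free boundary condition}
\begin{equation}\label{FB}
\langle Df(Du),e_1\rangle=0\quad\text{on }\p\R^n_+ .
\end{equation}
Denote by $\cS_F(\Omega)$ the set of all solutions in $C^2(\overline\Omega)$, with the topology of locally uniform convergence.

For $n\le3$ this set consists of affine functions. This is due to Jenkins \cite{Jen} and Simon \cite{Sim77} on $\R^n$, and to Guo--Xia \cite{GX} and Wang--Wei--Xia--Zhang \cite{WWXZ2} on $\R^n_+$. In every dimension a solution with one-sided linear growth is affine, by Bombieri--De Giorgi--Miranda \cite{BDM} and Simon \cite{Sim76} on $\R^n$ and by Wang--Wei--Xia--Zhang \cite{WWXZ} on $\R^n_+$. See also the growth gap of Yang \cite{Yang2}. For $n\ge4$ some growth condition is needed: following work of Mooney \cite{Moo}, Mooney--Yang \cite{MY} found an integrand with a nonlinear solution on $\R^4$. As noted in \cite{WWXZ}, their solution also satisfies \eqref{FB}.

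This leaves the question of how much rigidity survives once the Bernstein theorem fails. For harmonic functions, Liouville's theorem extends to the statement that those of a given polynomial growth form a finite-dimensional space (see Colding--Minicozzi \cite{CM} for manifolds), while the space of all harmonic functions is infinite-dimensional. Our main result is that for \eqref{AMSE} in dimension four, finite dimensionality holds with no restriction on the growth.

\begin{theorem}\label{Thm:graphs}
Let $F$ be a smooth elliptic integrand on $\R^5$, and let $\Omega=\R^4$ or $\R^4_+$. Then $\cS_F(\Omega)$ has finite topological dimension. Moreover, there is an integer $N=N(F)$ such that almost every $(p_1,\dots,p_N)\in\Omega^N$ has the following property: whenever $u,u'\in\cS_F(\Omega)$ satisfy
\[
u(p_i)=u'(p_i)\quad\text{for }i=1,\dots,N,
\]
one has $u\equiv u'$.
\end{theorem}

Adding a linear function to $F$ turns a constant contact angle into \eqref{FB}, see \cite{DPM15,WWXZ}. We therefore also obtain:

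\begin{corollary}\label{Cor:cap}
Theorem \ref{Thm:graphs} holds on $\R^4_+$, with $N=N(F,\omega_0)$, when \eqref{FB} is replaced by the capillary condition $\langle Df(Du),e_1\rangle=\omega_0$, where $\omega_0\in(-F(e_1),F(-e_1))$.
\end{corollary}

Theorem \ref{Thm:graphs} follows from a result in which the hypersurfaces need be neither graphical nor smooth. Let $H$ be $\R^{n+1}$ or $\R^{n+1}_+$. For a set $E\subset H$ of locally finite perimeter put
\[
P(E;U)=\int_{\p^*E\cap H\cap U}F(\nu_E)\rd\cH^n .
\]
We call $E$ an \emph{entire minimizer} if $P(E;U)\le P(G;U)$ for every bounded open $U\subset\R^{n+1}$ and every $G\subset H$ with $E\triangle G\Subset U$. The entire minimizers form a compact metric space $\cM_F(H)$ under
\[
\mathbf d(E,E')=\int_{E\triangle E'}e^{-|z|}\rd z .
\]

\begin{theorem}\label{Thm:min}
Let $n\in\{3,4\}$ and let $F$ be a smooth elliptic integrand on $\R^{n+1}$. There are constants $C$ and $k_0$, depending only on $F$, such that for each $\varepsilon\in(0,1)$ the space $\cM_F(H)$ is a union of at most $C\varepsilon^{-k_0}$ sets of diameter at most $\varepsilon$.
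\end{theorem}

The space $\cM_F(H)$ contains the singular cone of Morgan \cite{Mor} for suitable $F$, and it contains every blow-up of every local minimizer. So Theorem \ref{Thm:min} also places all singularity models in $\R^4$ and $\R^5$ in one finite-dimensional family.

The closest earlier results concern the area integrand and fix the tangent cone at infinity. Simon--Solomon \cite{SS} classified the minimal hypersurfaces asymptotic to a minimizing quadratic cone, and Chan \cite{Chan} constructed finite-dimensional families asymptotic to other regular cones. Edelen--Sz\'ekelyhidi \cite{ES} proved a Liouville theorem near cylindrical cones, and the Bombieri--De Giorgi--Giusti graph was recently shown to be determined, up to its symmetries, by its blow-down \cite{BDGu}. For a general $F$ there is no monotonicity formula \cite{All}, so a cone at infinity is not available. The only general information on the singular set is the Schoen--Simon--Almgren bound \cite{SSA}, which for $n=4$ permits sets of any dimension below two.

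The key step is an estimate for the difference of two arbitrary minimizers which holds across their singular sets. Let $r_E(z)$ be the regularity scale of $E$ at $z$, defined in \eqref{def:r}. It vanishes exactly on the singular set.

\begin{theorem}\label{Thm:est}
Let $n\in\{3,4\}$. There is $C=C(F)$ such that all $E,E'\in\cM_F(H)$ satisfy
\begin{equation}\label{main-est}
\int_{E\triangle E'}\frac{e^{-|z|}}{\min\{r_E(z),1\}^{2}}\rd z\le C\int_{E\triangle E'}e^{-|z|}\rd z .
\end{equation}
\end{theorem}

It is essential that the right-hand side is linear in the distance and that $E$ and $E'$ may cross. Non-concentration estimates relative to a cylindrical cone go back to Simon \cite{Sim93}, see also \cite{ES}. In \eqref{main-est} no model is fixed.

Our constants come from compactness and are not explicit. The assumption $n\le4$ is used only in \eqref{n4a} and \eqref{n4b}. We do not know whether the theorems hold for $n\ge5$.

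We now describe the proof of Theorem \ref{Thm:est}. Where the two boundaries are smooth and close, their distance $w$ is approximately a Jacobi field. Two facts are combined.
\begin{itemize}
\item If $w$ has a sign, it cannot concentrate near the singular set. This remains true up to an error which measures how much the two boundaries cross (Proposition \ref{Prop:step}).
\item Crossing costs energy, because the corners of $E\cup E'$ and $E\cap E'$ can be smoothed. By minimality, the total gain is at most the cost of reconnecting these two sets to $E$ and $E'$ near a sphere. The sphere cannot in general avoid the singular set. For $n\le4$, however, the cost on a well-chosen sphere is controlled by the square of the weighted volume that we want to estimate (Proposition \ref{Prop:cross}).
\end{itemize}
Since the singular set has dimension less than $n-2$, the error in the first step comes with a small factor and can be absorbed. Once \eqref{main-est} is known, normalized differences of minimizers are precompact, and iteration over scales gives Theorem \ref{Thm:min}.

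Several ingredients are borrowed. Exchanging union and intersection is the basic tool of Moser \cite{Mos} and Bangert \cite{Ban}. Positive Jacobi fields are extracted from ordered minimizers in \cite{Sim87}, and the regularity scale is that of Cheeger--Naber \cite{CN}. The passage from a compactness estimate to finite dimension is familiar from \cite{CM,Kle,Lad}, and determination by generic point values from \cite{FR}.

\medskip
\noindent\emph{Organization of the paper.} Section \ref{Sec:2} collects facts on minimizers and their regularity scale. Section \ref{Sec:3} contains the integral estimates for Jacobi fields and for almost ordered minimizers. Section \ref{Sec:4} proves the crossing inequality, and Section \ref{Sec:5} the main results.

\section{Preliminaries}\label{Sec:2}

From now on $n\in\{3,4\}$. Unless we say otherwise, constants depend only on $F$. We write $B_t(z)$ for an open ball in $\R^{n+1}$, $B_t=B_t(0)$, and $\bar D$ for the gradient in $\R^{n+1}$. In order to translate and rescale freely, we let $H$ be $\R^{n+1}$ or any half-space $\{x_1>a\}$. In compactness arguments $H$ may vary along the sequence.

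\subsection{Anisotropic minimizers}
For an entire minimizer $E$ let $\Sg$ be the closure of $\p^*E\cap H$. We take $E$ to be open, with boundary $\Sg\cap H$ in $H$. A point lies in $\reg\Sg$ if near it $\Sg$ is a smooth hypersurface, either without boundary or meeting $\p H$ transversally along its boundary. The other points form $\sing\Sg$. On $\reg\Sg$ let $\nu$ be the outer normal, $h$ the second fundamental form, $\nu_F=\bar DF(\nu)$, $A_F=\bar D^2F(\nu)$ and $h_F=d\nu_F=A_F\circ h$. Then $\tr h_F=0$, and $\nu_F$ is tangent to $\p H$ along the boundary.

We use the following regularity theory. See \cite{SSA} for the interior and De Philippis--Maggi \cite{DPM15,DPM17} for the free boundary.

\begin{proposition}\label{Prop:known}
\leavevmode
\begin{enumerate}
\item[(a)] For $x\in\Sg$ and $t>0$ one has $ct^n\le\cH^n(\Sg\cap B_t(x))\le Ct^n$, and both $E$ and $H\setminus E$ have volume at least $ct^{n+1}$ in $B_t(x)$.
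\item[(b)] Every sequence of entire minimizers has a subsequence converging in $L^1_{loc}$ to an entire minimizer. The boundaries converge locally in the Hausdorff sense.
\item[(c)] If $E_j\to E$ and $x\in\reg\Sg$, then near $x$ the set $\Sg_j$ is, for large $j$, a single smooth graph converging smoothly to $\Sg$. In particular, a point at which some blow-up is bounded by a hyperplane or half-hyperplane is regular.
\item[(d)] $\cH^{n-2}(\sing\Sg)=0$.
\end{enumerate}
\end{proposition}

A second minimizer in the same $H$ will be called $E'$, with boundary $\Sg'$. We put
\[
\cD=(E\setminus\overline{E'})\cup(E'\setminus\overline E),
\]
which equals $E\triangle E'$ up to a null set. Applying (a) to $E'$ gives $c_*>0$ such that
\begin{equation}\label{dens}
|\cD\cap B_t(z)|\ge c_*t^{n+1}\quad\text{if }z\in\overline\cD\text{ and }t\le\dist(z,\Sg).
\end{equation}

The next lemma is a weak half-space theorem. Compare \cite{Yang1} when $H=\R^{n+1}$.

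\begin{lemma}\label{Lem:flat}
If $\Sg\supset\Pi\cap\overline H\ne\emptyset$ for a hyperplane $\Pi$, then $\Sg=\Pi\cap\overline H$, and $\Pi$ is transversal to $\p H$.
\end{lemma}

\begin{proof}
We first recall the strong maximum principle (cf.\ \cite{SW}): if a minimizer $G$ lies in $\{\ell>0\}$, with $\ell$ affine, then $\overline G\cap\{\ell=0\}\cap H$ is open in $\{\ell=0\}$. If not, a closed $n$-disc in $\{\ell=0\}\cap H$, with centre $y_0$ and radius $\rho$, meets $\overline G$ in exactly one point $z$, which lies on its boundary. Put $g(y)=|y-y_0|^{-k}-\rho^{-k}$ on $\{\ell=0\}$, and extend $g$ to be constant in the normal direction. For $k$ large and then $\varepsilon$ small, the field $X=\bar DF(\bar D(\varepsilon g-\ell))$ has positive divergence in a small ball $B$ around $z$, and $\ell-\varepsilon g>0$ on $\overline G\cap\p B$. Removing $B\cap\{\ell-\varepsilon g<\varepsilon'\}$ from $G$, with $\varepsilon'>0$ small, then lowers the energy, by the divergence theorem for $X$. This is a contradiction.

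Now let $\Pi=\{\ell=0\}$. If $\Pi$ were parallel to $\p H$, the boundary of a blow-down would contain $\p H$, contradicting (d). The set $(\Pi\cap\overline H)\setminus\sing\Sg$ is connected, so near it $E$ lies on one fixed side, say $\{\ell<0\}$. Put $G=E\cap\{\ell>0\}$. Then $P(E;\cdot)=P(G;\cdot)+P(E\setminus G;\cdot)$. Since $P$ is subadditive under unions, $G$ is an entire minimizer. Suppose that $G\ne\emptyset$.

If $H=\R^{n+1}$, blow down $E$ and $G$ at a point of $\Pi$. The closure of the limit $G_\infty$ contains that point, and hence contains $\Gamma:=\Pi$ by the maximum principle.

If $H$ is a half-space, put $\Gamma=\Pi\cap\p H$. Let $\phi\in(0,\pi)$ be the angle around $\Gamma$, measured from $\p H\cap\{\ell>0\}$, and let $\phi_0=\sup_G\phi\in(0,\pi)$. Choose $z_j\in G$ with $\phi(z_j)\to\phi_0$. Translate along $\Gamma$ and dilate about a point of $\Gamma$ so that $z_j$ converges to a point of $H$. The limit $G_\infty$ lies in $\{\phi<\phi_0\}$, and by (a) it touches $\{\phi=\phi_0\}$ inside $H$. So its closure contains this half-hyperplane, and again contains $\Gamma$.

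In both cases $\Gamma$ lies in the boundary of the limit of the rescaled sets $E$, and by (d) it contains a regular point of that limit. Near this point the rescaled boundaries are single graphs by (c), so they coincide with $\Pi$. Hence $G_\infty$ is empty there, a contradiction. Thus $G=\emptyset$. The same argument applies to $H\setminus E$, which is a minimizer for $F(-\,\cdot)$.
\end{proof}

\subsection{The regularity scale}
For $z\in\R^{n+1}$ define
\begin{equation}\label{def:r}
r_E(z)=\sup\big\{t>0:\ B_t(z)\cap\sing\Sg=\emptyset,\ |h|\le1/t\text{ on }\Sg\cap B_t(z)\big\},
\end{equation}
with $\sup\emptyset=0$. Either $r_E\equiv\infty$, or $r_E$ is finite and $1$-Lipschitz. We abbreviate
\[
r=r_E,\qquad \varrho=\min\{r_E,1\}.
\]

\begin{lemma}\label{Lem:scale}
If $E_j\to E$ and $z_j\to z$, then $r_{E_j}(z_j)\to r_E(z)$. Moreover, there is $d\in(0,n-2)$ such that, for $0<t\le R$, the set $\{r\le t\}\cap B_R(z)$ can be covered by $C(R/t)^d$ balls of radius $t$. In particular,
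\begin{equation}\label{vol}
\int_{B_R(z)}r^{-2}\le CR^{n-1}.
\end{equation}
\end{lemma}

\begin{proof}
Lower semicontinuity follows from (b) and (c). Conversely, let $t<\limsup r_{E_j}(z_j)$ and $x\in\Sg\cap B_t(z)$. A blow-up of $E$ at $x$ is a limit of rescalings of the $E_j$ whose curvatures tend to zero locally uniformly. Their contact angles with $\p H$ stay away from $0$ and $\pi$, because $\langle\bar DF(\pm e_1),e_1\rangle\neq0$. So the boundary of the blow-up contains a hyperplane or a half-hyperplane. By Lemma \ref{Lem:flat} and (c), $x$ is regular and $|h(x)|\le1/t$. This proves continuity.

By (d), $\sing\Sg\cap\overline B_1$ is covered by finitely many open balls whose radii satisfy $\sum\rho_i^{n-2}<1/4$. On the rest of $\overline B_1$ the regularity scale has a positive lower bound, for $E$ and for all nearby minimizers. By compactness, finitely many such families of balls suffice for all $E$. Hence there are $t_*,\rho_*>0$ and $d\in(0,n-2)$ such that $\{r\le t_*\}\cap\overline B_1$ is always covered by balls with $\rho_*\le\rho_i\le1/2$ and $\sum\rho_i^d\le1$. Starting from $B_R(z)$, apply this repeatedly to every ball of radius at least $t/t_*$. The final balls have radii comparable to $t$, and the sum of the $d$-th powers of their radii is at most $R^d$. This gives the covering, and \eqref{vol} follows by summing over dyadic values of $t$.
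\end{proof}

\subsection{Nearby minimizers}
By (b), (c) and Lemma \ref{Lem:scale}, the pairs $(E,x)$ with $x\in\Sg$ and $r(x)\ge1$ form, modulo translations, a family that is compact in the smooth topology near $x$. Hence $|\nabla^kh|\le C_kr^{-k-1}$, and there is $c_1>0$ such that
\[
\Phi(x,t)=x+t\nu_F(x),\qquad x\in\reg\Sg,\quad |t|<c_1\varrho(x),
\]
is a diffeomorphism onto a relatively open subset of $\overline H$, in which $E=\{t<0\}$. Here we use that $\nu_F$ is tangent to $\p H$ along the boundary. We take $c_1$ so small that $|\Phi(x,t)-x|\le\varrho(x)/4$.

Let $w$ be a Lipschitz function on $\reg\Sg$. The energy density of the graph $\{t=w(x)\}$, with respect to $\cH^n$ on $\Sg$, is
\[
\det(I+wh_F)\,F\big(\nu-F(\nu)p\big),
\]
where $p\perp\nu_F$ is determined by $\langle p,(I+wh_F)\xi\rangle=dw(\xi)$ for $\xi\in T\Sg$. Since $\tr h_F=0$ and $p\perp\nu_F$, there is no first-order term. The density equals
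\begin{equation}\label{expand}
F(\nu)+\tfrac12\big(\langle a\nabla w,\nabla w\rangle-qw^2\big)+O\big((|\nabla w|+|h||w|)^3\big),
\end{equation}
where $a=F(\nu)^2A_F$ and $q=F(\nu)\tr(h_F^2)$. The function $q$ is comparable to $|h|^2$. We call $\psi$ a \emph{Jacobi field} if
\begin{equation}\label{Jac}
\dv_\Sg(a\nabla\psi)+q\psi=0,\qquad\text{and $a\nabla\psi$ is tangent to the boundary along $\p H$.}
\end{equation}
Minimality gives the stability inequality (cf.\ \cite{GX,WWXZ})
\begin{equation}\label{stab}
\int_\Sg|h|^2\varphi^2\le C\int_\Sg|\nabla\varphi|^2
\end{equation}
for Lipschitz $\varphi$ with compact support in $\reg\Sg$. The function $\varphi$ need not vanish on $\p H$.

\begin{lemma}\label{Lem:graph}
There are $c_0\in(0,\frac1{10})$ and $\delta_0>0$ with the following property. Let $x\in\Sg$, let $\rho\le r(x)$ be positive and finite, and suppose that
\begin{equation}\label{close}
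|\cD\cap B_\rho(x)|\le\delta_0\rho^{n+1}.
\end{equation}
\begin{enumerate}
\item[(i)] There is a cylinder $Q=B'\times I\subset B_{\rho/2}(x)$, independent of $E'$, with $B_{c_0\rho}(x)\subset\frac12B'\times I$. Either $Q\subset H$, or its axis is parallel to $\p H$ and $\p H$ meets $\frac1{10}B'\times I$. In $Q\cap H$ the sets $E,E'$ are the subgraphs of smooth functions $u,u'$, with gradients bounded by $C$ and values in the middle third of $I$.
\item[(ii)] Over $\Sg\cap B_{c_0\rho}(x)$ the boundary $\Sg'$ is a graph $\{y+w(y)\nu_F(y)\}$, and
\begin{equation}\label{wbound}
|w(x)|+\rho|\nabla w(x)|\le C\rho^{-n}|\cD\cap B_{c_0\rho}(x)|.
\end{equation}
If $\rho=\varrho(x)$, then $|w(x)|\le c_1\varrho(x)/2$, and $E'=\{t<w(x)\}$ on the fibre $\Phi(x,\cdot)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale to $\rho=1$. The graphical descriptions, with uniform $C^3$ bounds, follow from the compactness just noted and from (c). Near a boundary point we use the value of $\nu_F$ at that point as the axis. Write $f(y)=F(-y,1)$ in the coordinates of $Q$. Then $v=u'-u$ solves
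\begin{equation}\label{lin}
\dv(\mathsf A Dv)=0,\qquad \mathsf A=\int_0^1D^2f(Du+sDv)\rd s,
\end{equation}
with zero conormal derivative on $\p H$. This equation is uniformly elliptic with Lipschitz coefficients. So the $C^1$ norm of $v$ on a ball is bounded by its $L^1$ norm on a larger ball, which gives \eqref{wbound}.
\end{proof}

We finish with a chain lemma. It does not require $\reg\Sg$ to be connected.

\begin{lemma}\label{Lem:chain}
There is $\Lambda\ge1$ with the following property. Suppose that $r$ is finite and $x\in\reg\Sg$. Then $x$ can be joined, by curves in $\Sg\cap\{r\ge r(x)/\Lambda\}$ of length at most $\Lambda r(x)$,
\begin{enumerate}
\item[(i)] to a point where $|h|\ge1/(\Lambda r(x))$, and
\item[(ii)] to a point where $r=2r(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $r(x)=1$. By compactness and Lemma \ref{Lem:scale}, it is enough to show that on every component $M$ of $\reg\Sg$ one has $h\not\equiv0$ and $\sup_Mr=\infty$.

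If $h\equiv0$ on $M$, then $M$ is open and closed in the connected set $(\Pi\cap\overline H)\setminus\sing\Sg$ for some hyperplane $\Pi$. Lemma \ref{Lem:flat} then gives $r\equiv\infty$. This proves (i).

Let $y$ be the point given by (i). Then $r(y)$ is comparable to $r(x)$, and $|h|\ge c/r(x)$ on a disc in $M$ of radius $cr(x)$ around $y$. Thus
\begin{equation}\label{avg}
r(x)^{-2}\le C\int_{\{y\in M:\ |y-x|\le C\min\{r(x),r(y)\}\}}r(y)^{-n}|h(y)|^2\rd\cH^n(y).
\end{equation}
Suppose that $r\le K$ on $M$. Integrate \eqref{avg} over $M\cap B_R$ and use (a), and then \eqref{stab} on $M$. For large $R$ this gives
\[
K^{-2}\cH^n(M\cap B_R)\le C\int_{M\cap B_{2R}}|h|^2\le CR^{-2}\cH^n(M\cap B_{4R}).
\]
Here the singular set is removed with the cut-off
\begin{equation}\label{cutoff}
\xi_t=\min\{1,(r/t-1)_+\},
\end{equation}
whose Dirichlet integral on bounded sets is $O(t^{n-2-d})$. Iterating the inequality contradicts the area bound in (a). This proves (ii).
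\end{proof}

\section{Integral estimates}\label{Sec:3}

For a nonnegative Jacobi field, any polynomial bound improves to a weighted $L^1$ bound.

\begin{lemma}\label{Lem:Jacobi}
Let $r(0)\le1$ and $p>0$. If $\psi$ is a Jacobi field on $\reg\Sg\cap B_3$ with $0\le\psi\le r^{-p}$, then
\[
\int_{\Sg\cap B_2}r^{-2}\psi\le C(F,p).
\]
\end{lemma}

\begin{proof}
Put $s=3-|x|$ and $\rho=\min\{r,s\}$. The Harnack inequality and the gradient estimate for \eqref{Jac} give $|\nabla\psi|\le C\psi/\rho$. Fix $\varepsilon\in(0,1)$ with $p\varepsilon<n-2-d$. For $L>1$ let
\[
g(t)=\frac L\varepsilon\Big(\big(1+\tfrac tL\big)^\varepsilon-1\Big),\qquad \psi_L=g(\psi).
\]
The function $g$ is concave, and $\varepsilon g\le tg'\le g\le t$. Hence
\[
\dv_\Sg(a\nabla\psi_L)\le-\varepsilon q\psi_L,\qquad|\nabla\psi_L|\le C\psi_L/\rho,\qquad\psi_L\le C_Lr^{-p\varepsilon},
\]
and $\psi_L$ satisfies the boundary condition in \eqref{Jac}. By Lemma \ref{Lem:scale}, $r^{-2}\psi_L$ is integrable on $\Sg\cap B_3$.

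Let $\zeta=s^{p+2}$ and test with $\zeta\xi_t$, where $\xi_t$ is as in \eqref{cutoff}. The term containing $\nabla\xi_t$ is at most $C_Lt^{n-2-d-p\varepsilon}$. Letting $t\to0$, we obtain
\begin{equation}\label{test}
\int|h|^2\psi_L\zeta\le C\int\frac{\psi_L\zeta}{\rho s},
\end{equation}
with $C$ independent of $L$. All integrals are over subsets of $\Sg\cap B_3$.

Let $V=\{r\le\beta s\}$, with $\beta>0$ small. Outside $V$ we have $\rho\ge\beta s$ and $\psi_L\le(\beta s)^{-p}$. So both $r^{-2}\psi_L\zeta$ and $\psi_L\zeta/(\rho s)$ are bounded there by a constant $C_\beta$. For $x\in V$, the functions $\psi_L$ and $\zeta$ change by a bounded factor along the curve of Lemma \ref{Lem:chain}(i) and on the disc at its end. We may therefore insert the weight $\psi_L\zeta$ on both sides of \eqref{avg}. Integrating, and using \eqref{test}, we find
\[
\int_Vr^{-2}\psi_L\zeta\le C\int|h|^2\psi_L\zeta\le C\beta\int_Vr^{-2}\psi_L\zeta+C_\beta ,
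\]
where $C$ does not depend on $\beta$. Fix $\beta$ with $C\beta\le1/2$, absorb, and let $L\to\infty$.
\end{proof}

We now transfer this to two minimizers. When $r$ is finite, we measure their crossing at $x\in\reg\Sg$ by
\begin{equation}\label{def:chi}
\chi(x)=r(x)^{-n}\min\big\{|(E\setminus E')\cap B_{c_0r(x)}(x)|,\ |(E'\setminus E)\cap B_{c_0r(x)}(x)|\big\}.
\end{equation}
This quantity scales like a length.

We also fix a constant $\kappa$. Let $\kappa_0=1/(4\Lambda)$. By iterating Lemma \ref{Lem:chain}(ii), any $x\in\reg\Sg\cap B_3$ is joined to $\{r\ge\kappa_0\}$ by a curve in $\reg\Sg\cap B_{7/2}$. This curve is covered by a chain of at most $C\log(8/r(x))$ balls $B_{cr(y)}(y)$, provided that $r(0)\le1$. In the same way, every component of $\reg\Sg'\cap B_4$ which meets $B_3$ reaches $\{r_{E'}\ge\kappa_0\}\cap B_{7/2}$, and so has area at least $c\kappa_0^n$. On the other hand, Lemma \ref{Lem:scale} and (a) give
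\[
\cH^n(\Sg'\cap B_4\cap\{r\le\kappa\})\le C\kappa^{n-d}.
\]
We can therefore fix $\kappa\le\kappa_0/2$ so that
\begin{equation}\label{reach}
\text{every component of $\reg\Sg\cap B_4$ or of $\reg\Sg'\cap B_4$ which meets $B_3$ also meets $\{r>\kappa\}$.}
\end{equation}

\begin{proposition}\label{Prop:step}
There is $C_0=C_0(F)$ with the following property. For every $\theta\in(0,1)$ there is $\gamma\in(0,1)$ such that, if $r(0)\le1$ and $|\cD\cap B_5|\le\gamma$, then
\begin{equation}\label{step}
\int_{\cD\cap B_1\cap\{r\ge\theta\}}r^{-2}\le C_0\,\big|\cD\cap B_4\cap\{r>\kappa\}\big|+\gamma^{-1}\sup_{\Sg\cap B_4\cap\{r\ge\gamma\}}\chi .
\end{equation}
\end{proposition}

\begin{proof}
Suppose that, for some $C_0$ and $\theta$, \eqref{step} fails for pairs $E_j,E_j'$ with $\gamma=1/j$. We show that $C_0$ is then bounded in terms of $F$ alone. Let $I_j>0$ be the left-hand side. After passing to a subsequence, $E_j\to E$, and $E'_j\to E$ in $B_5$. On compact subsets of $\reg\Sg\cap B_5$, the boundary $\Sg_j'$ is the graph over $\Sg_j$ of a function $w_j$ tending smoothly to zero. Put $v_j=w_j/I_j$.

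The failure of \eqref{step} has two consequences. First, \eqref{wbound} gives
\[
\limsup|v_j|\le C/C_0\quad\text{on }\Sg\cap B_{7/2}\cap\{r\ge\kappa_0\}.
\]
Second, $\chi_j/I_j\to0$ locally uniformly on $\reg\Sg\cap B_4$. Fix $y$ in this set and use the cylinder of Lemma \ref{Lem:graph}. For each $j$, either the positive or the negative part of $u_j'-u_j$ has $L^1$ norm $o(I_j)$ on a ball of radius $cr(y)$. That part is a subsolution of \eqref{lin}, so it is uniformly $o(I_j)$ on a smaller ball. After adding a constant of size $o(I_j)$ we may apply the Harnack inequality, which yields
\[
\sup_{B_{cr(y)}(y)}|v_j|\le C\inf_{B_{cr(y)}(y)}|v_j|+o(1).
\]
Following the chains described above, we obtain $p=p(F)$ such that
\[
\limsup|v_j|\le (C/C_0)\,r^{-p}\quad\text{locally uniformly on }\reg\Sg\cap B_3 .
\]

By elliptic estimates a subsequence of $v_j$ converges locally smoothly. By \eqref{expand} the limit $v$ is a Jacobi field. It has one sign near each point, so $|v|$ is a Jacobi field as well. By \eqref{dens}, for large $j$ the domain of integration in $I_j$ lies between $\Sg_j$ and $\Sg_j'$, over a fixed compact subset of $\reg\Sg\cap B_2$. Dividing by $I_j$ and using Lemma \ref{Lem:Jacobi}, we get
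\[
1\le C\int_{\Sg\cap B_2}r^{-2}|v|\le C/C_0 ,
\]
where $C$ does not depend on $\theta$.
\end{proof}

When the two minimizers are not close, unique continuation is enough.

\begin{lemma}\label{Lem:UC}
For every $\beta>0$ there is $c(\beta)>0$ such that, if $r(0)\le1$ and $|\cD\cap B_1|\ge\beta$, then
\[
|\cD\cap B_4\cap\{r>\kappa\}|\ge c(\beta).
\]
\end{lemma}

\begin{proof}
Otherwise compactness gives a pair with $r(0)\le1$ and $|\cD\cap B_1|\ge\beta$, such that $E=E'$ in the open set $B_4\cap\{r>\kappa\}$. Let $M$ be a component of $\reg\Sg\cap B_4$ which meets $B_3$. By (d), $(M\cap H)\setminus\sing\Sg'$ is connected. Consider the points of this set near which $E=E'$. They form an open subset, which is nonempty by \eqref{reach}. It is also closed, by Aronszajn's unique continuation theorem \cite{Aro} applied to \eqref{lin}. So $M\subset\Sg'$, with the same orientation. The same holds with $\Sg$ and $\Sg'$ interchanged.

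It follows that $1_E-1_{E'}$ is constant in $B_3\cap H$. Since $\Sg$ meets $B_3$, the constant is zero. This contradicts $|\cD\cap B_1|\ge\beta$.
\end{proof}

\section{Crossing inequality}\label{Sec:4}

In this section $r$ is finite. Define a measure $\mu$ and a number $\tau$ by
\[
\mu(U)=\int_{\cD\cap U}\varrho^{-2}\rd z,\qquad\tau=|\cD\cap B_{20}| .
\]

\subsection{Smoothing a corner}

\begin{lemma}\label{Lem:gain}
Suppose that \eqref{close} holds at $x\in\reg\Sg$ with $\rho=r(x)$. Then $E\cup E'$ and $E\cap E'$ can be modified in a compact subset of $B_\rho(x)$ so that the sum of their energies decreases by at least $c\rho^{n-2}\chi(x)^2$.
\end{lemma}

\begin{proof}
Take $Q$, $u$, $u'$ and $v=u'-u$ as in Lemma \ref{Lem:graph}, and work on the base of $Q\cap H$. Let $V_\pm$ solve \eqref{lin}, with zero conormal derivative on $\p H$ and with $V_\pm=v_\pm$ on $\p B'$. Here $v_\pm=\max\{\pm v,0\}$. These are subsolutions, so $V_\pm\ge v_\pm$. By uniqueness $V_+-V_-=v$. Hence
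\[
\vartheta:=V_+-v_+=V_--v_-=\min\{V_+,V_-\}.
\]
The function $\vartheta$ vanishes on $\p B'$, and $0\le\vartheta\le\sup|v|$. By the Harnack inequality,
\[
\inf_{\frac12B'}V_\pm\ge c\sup_{\frac12B'}v_\pm\ge c\chi(x).
\]
So $\vartheta\ge c\chi(x)$ on $\frac12B'$, and the Poincar\'e inequality gives $\int|D\vartheta|^2\ge c\rho^{n-2}\chi(x)^2$.

Put $\overline u=\max\{u,u'\}$ and $\underline u=\min\{u,u'\}$. Replace them by $\overline u+t\vartheta$ and $\underline u-t\vartheta$, with $t\in(0,1)$. We have $Df(D\overline u)-Df(D\underline u)=\mathsf AD|v|$, and $D^2f$ is bounded on $\R^n$. Therefore the sum of the energies changes by at most
\[
t\int\langle\mathsf AD|v|,D\vartheta\rangle+Ct^2\int|D\vartheta|^2
=-2t\int\langle\mathsf AD\vartheta,D\vartheta\rangle+Ct^2\int|D\vartheta|^2 .
\]
The equality holds because $|v|+2\vartheta=V_++V_-$ solves \eqref{lin}. A small fixed $t$ gives the claim.
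\end{proof}

\subsection{Stopping balls}\label{Sub:stop}
Put $\eta=\kappa/8$, and let $0<\delta\le\min\{\delta_0,c_*\}$. The value of $\delta$ will be fixed in Section \ref{Sec:5}. Until then constants may depend on it.

Call a ball $B_t(y)\subset B_{20}$ \emph{bad} if $|\cD\cap B_t(y)|\ge\delta t^{n+1}$. Bad balls have radius at most $(\tau/\delta)^{1/(n+1)}$. Define the $\eta$-Lipschitz function
\[
b(z)=\sup\big\{(t-\eta|z-y|)_+:\ B_t(y)\text{ is bad}\big\}.
\]
By definition,
\begin{equation}\label{notbad}
|\cD\cap B_t(z)|<\delta t^{n+1}\quad\text{if }z\in B_{10}\text{ and }b(z)<t\le10 .
\end{equation}
Call a bad ball $B_t(y)$ a \emph{stopping ball} if $b(y)\le2t$. If a bad ball $B_t(y)$ is not a stopping ball, there is a bad ball $B_{t'}(y')$ with $t'-\eta|y-y'|>2t$. Then $t'>2t$, and $t'-\eta|z-y'|\ge t-\eta|z-y|$ for all $z$. Since the radii are bounded, the supremum defining $b$ may be restricted to stopping balls.

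Let
\[
\cG=\{x\in\Sg\cap B_9:\ \varrho(x)>b(x)\},\qquad O=\{\Phi(x,t):\ x\in\cG,\ |t|<c_1\varrho(x)\}.
\]
By \eqref{notbad} and Lemma \ref{Lem:graph}, in $O$ we have $E=\{t<0\}$ and $E'=\{t<w(x)\}$, where
\begin{equation}\label{wm}
|w|+\varrho|\nabla w|\le Cm,\qquad m(x):=\varrho(x)^{-n}|\cD\cap B_{c_0\varrho(x)}(x)| .
\end{equation}
Since $\varrho$ and $b$ are Lipschitz, there is $K\ge2$ such that
\begin{equation}\label{inO}
\{z\in\overline H:|z-x|\le2b(x)\}\subset O\quad\text{if }x\in\Sg\cap B_8\text{ and }\varrho(x)>Kb(x).
\end{equation}
Put $K_1=2K+1/\eta$ and $K_2=10K_1/\kappa$. We assume from now on that $\tau\le\tau_0$, where $\tau_0=\tau_0(F,\delta)$ is so small that all bad balls have radius at most $1/(20K_2)$.

\begin{lemma}\label{Lem:cover}
There are countably many disjoint stopping balls $B_{t_i}(y_i)$, with $\varrho(y_i)\le K_1t_i$, which have the following property. If $b(z)>0$ and $\varrho(z)\le Kb(z)$, then $\overline B_{Kb(z)}(z)$ lies in one of the balls $B_i^*=B_{5K_1t_i}(y_i)$. Moreover,
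\begin{equation}\label{sumt}
\sum_it_i^{n-1}\le C\mu(B_{20}).
\end{equation}
\end{lemma}

\begin{proof}
Given such a point $z$, choose a stopping ball $B_t(y)$ with $t-\eta|z-y|>b(z)/2$. Then $|z-y|<t/\eta$ and $b(z)<2t$. So $\varrho(y)\le K_1t$ and $\overline B_{Kb(z)}(z)\subset B_{K_1t}(y)$. Apply Vitali's covering lemma to the balls $B_{K_1t}(y)$. On a selected ball $B_{t_i}(y_i)$ we have $\varrho\le Ct_i$, and hence $\mu(B_{t_i}(y_i))\ge c\delta t_i^{n-1}$. Summing gives \eqref{sumt}.
\end{proof}

\subsection{Cutting through the singular set}

\begin{proposition}\label{Prop:cross}
Assume that $\tau\le\tau_0$. Let $x_1,\dots,x_l\in\reg\Sg\cap B_2$ and $\rho_j=r(x_j)\le1$. Suppose that the balls $B_{\rho_j}(x_j)$ are disjoint and satisfy \eqref{close}. Then
\[
\sum_j\rho_j^{n-2}\chi(x_j)^2\le C\mu(B_{20})^2 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the competitors.} Fix $s\in(5,6)$. Let $G_1^0$ and $G_2^0$ be equal to $E\cup E'$ and $E\cap E'$ in $B_s$, and to $E$ and $E'$ outside $B_s$. Their jump along $\p B_s$ has a cost that is linear in the distance from $E$ to $E'$, which is too large. We remove the jump inside $O$. On $\cG$ put
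\[
\zeta(x)=\min\Big\{1,\Big(\frac12+\frac{s-|x|}{\varrho(x)}\Big)_+\Big\},\qquad\cT=\big\{x\in\cG:\ \big||x|-s\big|\le\varrho(x)\big\}.
\]
Then $|\nabla\zeta|\le2/\varrho$. Define $G_i=G_i^0$ outside $O$, and
\[
G_1=\{t<\zeta w_+\},\qquad G_2=\{t<w-\zeta w_+\}\qquad\text{in }O .
\]
A fibre over $\cG\setminus\cT$ lies on one side of $\p B_s$, and $\zeta$ equals $1$ or $0$ accordingly. So $G_i$ differs from $G_i^0$ only at points over $\cT$ between $\Sg$ and $\Sg'$.

Consider the compact set
\[
S=\Big\{z:\ \text{there is }x\in\Sg\text{ with }\max\big\{\varrho(x),\,|z-x|,\,\big||x|-s\big|\big\}\le Kb(x)\Big\}.
\]
We claim that near any $z\in\overline H\setminus(O\cup S)$ the pair $(G_1,G_2)$ equals either $(E\cup E',E\cap E')$ or $(E,E')$.

First, $G_i=G_i^0$ near $z$. Otherwise $z$ is a limit of points $\Phi(x^k,t^k)$ with $x^k\in\cT$ and $|t^k|\le c_1\varrho(x^k)/2$. Let $x$ be a limit point of the $x^k$. If $\varrho(x)>b(x)$, then $z\in O$. If $\varrho(x)=b(x)$, then $z\in S$. Both are excluded.

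It remains to show that $z\notin\overline\cD$ when $z\in\p B_s$. Suppose that $z\in\overline\cD\cap\p B_s$, and let $x\in\Sg$ be a nearest point. If $z\neq x$, the ball around $z$ of radius $\min\{|z-x|,1\}$ is bad, by \eqref{dens}. Hence $|z-x|<1$ and $|z-x|\le2b(x)$. The last inequality is trivial if $z=x$. If $\varrho(x)\le Kb(x)$, then $z\in S$. If not, then $z\in O$ by \eqref{inO}. The claim follows.

Let $\varepsilon>0$. By Lemma \ref{Lem:cover}, each point of $S$ lies in a ball $B_i^*$ that meets $\p B_s$, or else in $\sing\Sg\cap\p B_s$. By (d) and compactness, $S$ is contained in a finite union $Z$ of open balls, with $Z\subset B_7\setminus B_4$ and
\[
\cH^n(\p Z)\le C\sum_{B_i^*\cap\p B_s\ne\emptyset}t_i^n+\varepsilon .
\]
The sets $G_1\setminus Z$ and $G_2\setminus Z$ are competitors for $E$ and $E'$ in $B_8$. They equal $E\cup E'$ and $E\cap E'$ in $B_3$. We modify them further in each ball $B_{\rho_j}(x_j)$ as in Lemma \ref{Lem:gain}.

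\smallskip
\emph{Step 2: the energy.} Over $\cT$ we compare the graphs of $\zeta w_+$ and $w-\zeta w_+$ with those of $0$ and $w$. By \eqref{expand} and \eqref{wm}, each of the four energy densities differs from $F(\nu)$ by at most $C\varrho^{-2}m^2$. Everywhere else outside $Z$ we use Step 1 and the inequality of measures
\[
P(E\cup E';\cdot)+P(E\cap E';\cdot)\le P(E;\cdot)+P(E';\cdot).
\]
Removing $Z$ costs at most $C\cH^n(\p Z)$. By the minimality of $E$ and $E'$, and after letting $\varepsilon\to0$,
\begin{equation}\label{cost}
c\sum_j\rho_j^{n-2}\chi(x_j)^2\le\int_\cT\varrho^{-2}m^2\rd\cH^n+\sum_{B_i^*\cap\p B_s\ne\emptyset}t_i^n .
\end{equation}

\smallskip
\emph{Step 3: the choice of the sphere.} Put
\[
J_1(s)=\int_{\cD\cap\{||z|-s|\le4\varrho(z)\}}\varrho^{-\frac{n+2}2}\rd z,\qquad J_2(s)=\sum_{B_i^*\cap\p B_s\ne\emptyset}t_i^{n/2}.
\]
The definition of $m$ gives $\varrho^{(n-2)/2}m\le CJ_1(s)$ on $\cT$. Fubini's theorem and (a) give $\int_\cT\varrho^{-(n+2)/2}m\le CJ_1(s)$. So the right-hand side of \eqref{cost} is at most $C(J_1(s)+J_2(s))^2$. Since $n\le4$, $\varrho\le1$ and $t_i\le1$, we have
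\begin{align}
\int_5^6J_1(s)\rd s&\le C\int_{\cD\cap B_{10}}\varrho^{-n/2}\rd z\le C\mu(B_{20}),\label{n4a}\\
\int_5^6J_2(s)\rd s&\le C\sum_it_i^{\frac n2+1}\le C\sum_it_i^{n-1}\le C\mu(B_{20}).\label{n4b}
\end{align}
Hence $J_1(s)+J_2(s)\le C\mu(B_{20})$ for some $s\in(5,6)$, and the proof is complete.
\end{proof}

\section{Proof of the main results}\label{Sec:5}

\begin{proof}[Proof of Theorem \ref{Thm:est}]
We may assume that $r$ is finite. We will show that for every $\sigma>0$ there is $C_\sigma$ such that
\begin{equation}\label{local}
\mu(B_1)\le C_\sigma|\cD\cap B_{20}|+\sigma\mu(B_{20}).
\end{equation}
This suffices. Indeed, apply \eqref{local} with centre $y$, multiply by $e^{-|y|}$ and integrate in $y$. The result is
\[
\int e^{-|z|}\rd\mu\le CC_\sigma\,\mathbf d(E,E')+C\sigma\int e^{-|z|}\rd\mu .
\]
The last integral is finite by \eqref{vol}, and it is absorbed when $\sigma$ is small.

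The constants are chosen in the following order. First, $\theta\in(0,\kappa/2)$ is fixed by \eqref{theta} below and depends only on $F$. Next, $\gamma$ is given by Proposition \ref{Prop:step}. Then we fix $\delta\le\min\{\delta_0,c_*\}$ with
\begin{equation}\label{delta}
10^{n+1}\delta\le\min\{\gamma,\delta_0\gamma^{n+1}\},
\end{equation}
and this determines $\tau_0$. If $\tau>\tau_0$, then \eqref{local} follows from \eqref{vol}. So we assume that $\tau\le\tau_0$.

Put
\[
\tilde b(z)=\max\{b(z),\eta(|z|-1)\},\qquad\cU=B_2\cap\{\varrho>\tilde b\}.
\]
The function $\tilde b$ is $\eta$-Lipschitz and $\eta=\kappa/8$. Therefore
\begin{equation}\label{up}
B_{4t}(y)\cap\{\varrho>\kappa t\}\subset\cU\quad\text{if }\tilde b(y)\le\kappa t/2\text{ and }t\le1/20 .
\end{equation}

\smallskip
\emph{Step 1: we show that $\mu(B_1)\le C\mu(\cU)$.} By Lemma \ref{Lem:cover}, the set $B_1\setminus\cU$ is covered, up to a null set, by those $B_i^*$ which meet $B_1$. For such an index put $T_i=K_2t_i\le1/20$. Then $r(y_i)\le T_i$ and $\tilde b(y_i)\le5K_1t_i=\kappa T_i/2$. By \eqref{up}, the set
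\[
W_i=B_{4T_i}(y_i)\cap\{\varrho>\kappa T_i\}
\]
lies in $\cU$. Since $B_{t_i}(y_i)$ is bad, Lemma \ref{Lem:UC} at scale $T_i$ gives $\mu(W_i)\ge ct_i^{n-1}$. By \eqref{vol}, $\mu(B_i^*)\le Ct_i^{n-1}$. If $z\in W_i$, then $t_i$ is comparable to $\varrho(z)$ and $|z-y_i|\le Ct_i$. As the balls $B_{t_i}(y_i)$ are disjoint, the sets $W_i$ have bounded overlap. Summing over $i$ completes this step.

\smallskip
\emph{Step 2: an inequality at one scale.} Let $t\le1/20$. Choose a maximal $t$-separated subset $\{z_i\}$ of $\cU\cap\{\varrho\le\kappa t/2\}$. By Lemma \ref{Lem:scale} it has at most $Ct^{-d}$ points. We have $|z_i|\le1+4t$, and $\varrho=r\le5t$ on $B_{4t}(z_i)$. By \eqref{notbad} and \eqref{delta},
\begin{equation}\label{small}
|\cD\cap B_{10t}(z_i)|\le\min\{\gamma,\delta_0\gamma^{n+1}\}\,t^{n+1}.
\end{equation}
So Proposition \ref{Prop:step} applies at scale $t$ around $z_i$. It gives points $x_i\in\Sg\cap B_{4t}(z_i)$, with $r(x_i)\ge\gamma t$, such that
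\[
\mu\big(B_t(z_i)\cap\{\varrho\ge\theta t\}\big)\le25C_0\,\mu\big(B_{4t}(z_i)\cap\{\varrho>\kappa t\}\big)+2\gamma^{-1}t^{n-2}\chi(x_i).
\]
If the supremum in \eqref{step} is over the empty set, the last term is omitted.

By \eqref{small}, the balls $B_{r(x_i)}(x_i)\subset B_{9t}(z_i)$ satisfy \eqref{close}. They can be divided into a bounded number of disjoint families. Put $\alpha=(n-2-d)/2>0$. The Cauchy--Schwarz inequality and Proposition \ref{Prop:cross} yield
\[
\sum_it^{n-2}\chi(x_i)\le Ct^{\alpha}\Big(\sum_ir(x_i)^{n-2}\chi(x_i)^2\Big)^{1/2}\le Ct^\alpha\mu(B_{20}).
\]
Summing over $i$ and using \eqref{up}, we arrive at
\begin{equation}\label{onescale}
\mu\big(\cU\cap\{\theta t\le\varrho\le\kappa t/2\}\big)\le C_1\,\mu\big(\cU\cap\{\kappa t<\varrho\le5t\}\big)+Ct^\alpha\mu(B_{20}).
\end{equation}
Here $C_1$ is $25C_0$ times a dimensional overlap constant. In particular it does not depend on $\theta$, and we may define $\theta$ by
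\begin{equation}\label{theta}
\log\frac\kappa{2\theta}=2C_1\log\frac5\kappa .
\end{equation}

\smallskip
\emph{Step 3: summation over scales.} Let $t_0\le1/20$, and integrate \eqref{onescale} against $\rd t/t$ over $(0,t_0]$. On the left, each point of $\cU\cap\{\varrho\le\theta t_0\}$ receives the weight $\log(\kappa/2\theta)$. On the right, each point of $\cU$ receives at most the weight $C_1\log(5/\kappa)$. By \eqref{theta},
\[
\mu(\cU\cap\{\varrho\le\theta t_0\})\le\tfrac12\mu(\cU)+Ct_0^\alpha\mu(B_{20}).
\]
Also $\mu(\cU\cap\{\varrho>\theta t_0\})\le(\theta t_0)^{-2}\tau$. Hence
\[
\mu(\cU)\le2(\theta t_0)^{-2}\tau+Ct_0^\alpha\mu(B_{20}),
\]
with $C$ independent of $t_0$. Together with Step 1, this gives \eqref{local} for small $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:min}]
Now $H$ is $\R^{n+1}$ or $\R^{n+1}_+$, so that $\cM=\cM_F(H)$ is invariant under dilations. Put
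\[
\mathbf d_R(E,E')=\mathbf d(E/R,E'/R)=R^{-n-1}\int_{E\triangle E'}e^{-|z|/R}\rd z .
\]
We claim that there is $N_0$ such that, for every $\lambda>0$, each subset $X\subset\cM$ of $\mathbf d_1$-diameter at most $\lambda$ is a union of at most $N_0$ sets of $\mathbf d_{1/2}$-diameter at most $\lambda/2$.

Fix $E\in X$ and let $V=B_L\cap\{r_E\ge\beta\}$. By Theorem \ref{Thm:est}, every $E'\in X$ satisfies
\[
2^{n+1}\int_{(E\triangle E')\setminus V}e^{-2|z|}\rd z\le C(e^{-L}+\beta^2)\lambda\le\frac\lambda8 ,
\]
once $L$ and $\beta\in(0,1)$ are suitably fixed in terms of $F$. Suppose first that $\lambda\le\lambda_0$, where $\lambda_0=\lambda_0(F)$ is small. By \eqref{dens}, the set $(E\triangle E')\cap V$ lies within distance $C\lambda^{1/(n+1)}$ of $\Sg$. It is therefore covered by a bounded number of the cylinders $\frac12B'\times I$ of Lemma \ref{Lem:graph}, with $\rho=\beta/2$. These can be chosen independently of $E'$. In each of them, \eqref{lin} gives $\|u'-u\|_{C^1}\le C\lambda$. Bounded sets in $C^1$ are totally bounded in $C^0$. So $X$ splits into a bounded number of classes such that any $E',E''$ in one class satisfy
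\[
2^{n+1}|(E'\triangle E'')\cap V|\le\lambda/4 .
\]
Each class has $\mathbf d_{1/2}$-diameter at most $\lambda/2$. For $\lambda>\lambda_0$ the claim follows from the compactness of $\cM$.

By scaling, the claim holds with $\mathbf d_R$ and $\mathbf d_{R/2}$ in place of $\mathbf d_1$ and $\mathbf d_{1/2}$. For every $R$, the $\mathbf d_R$-diameter of $\cM$ is at most $C_2=\int e^{-|z|}\rd z$. Start from $R=2^k$ and apply the claim $k$ times. This shows that $\cM$ is a union of at most $N_0^k$ sets of $\mathbf d$-diameter at most $2^{-k}C_2$. The theorem follows, with $k_0=\log_2N_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:graphs}]
Let $n=4$, $H=\Omega\times\R$ and $u\in\cS_F(\Omega)$. The field $\bar DF(-Du,1)$ is divergence-free and tangent to $\p H$. It calibrates the subgraph $E_u$, so $E_u\in\cM_F(H)$. By elliptic regularity $u$ is smooth. By Proposition \ref{Prop:known}(c), the map $u\mapsto E_u$ is a homeomorphism onto its image. Topological dimension does not exceed box-counting dimension, so $\dim\cS_F(\Omega)\le k_0$.

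Fix an integer $N>4k_0$. Call $(p_1,\dots,p_N)$ \emph{exceptional} if there are distinct solutions $u,u'$ such that $v=u'-u$ vanishes at every $p_i$. The function $v$ solves a linear elliptic equation with smooth coefficients. By \cite{Aro} it vanishes only to finite order at each $p_i$. Hence there are multi-indices $\beta_i$, a closed cube $Y\subset\Omega$ containing the points, and an integer $L$ such that
\begin{equation}\label{exc}
\p^{\beta_i}v(p_i)=0,\qquad|D\p^{\beta_i}v(p_i)|\ge1/L,\qquad\|u\|_{C^{2k+4}(Y)}+\|u'\|_{C^{2k+4}(Y)}\le L,
\end{equation}
where $k=2+\max|\beta_i|$. There are only countably many choices of $(\beta_i)$, $Y$ and $L$. It is therefore enough to show that, for each choice, the tuples satisfying \eqref{exc} form a null set.

If two solutions $u,\tilde u$ have $C^{2k+4}(Y)$ norm at most $L$, then interpolation gives
\[
\|u-\tilde u\|_{C^k(Y)}\le C\|u-\tilde u\|_{L^1(Y)}^{1/2}\le C\,\mathbf d(E_u,E_{\tilde u})^{1/2}.
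\]
Here and below $C$ may depend on the choice we have made. By Theorem \ref{Thm:min}, all the differences $v$ in \eqref{exc} lie within $\varepsilon$, in $C^k(Y)$, of at most $C\varepsilon^{-4k_0}$ such differences $\tilde v$. If $v$ is this close to $\tilde v$ and $\varepsilon$ is small, then $p_i$ lies in
\[
\big\{y\in Y:\ |\p^{\beta_i}\tilde v(y)|\le\varepsilon,\ |D\p^{\beta_i}\tilde v(y)|\ge1/(2L)\big\}.
\]
Since $\p^{\beta_i}\tilde v$ is bounded in $C^2(Y)$, this set has measure at most $C\varepsilon$. So the tuples satisfying \eqref{exc} have outer measure at most $C\varepsilon^{N-4k_0}$. Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:cap}]
The first coordinates of the interior points of the Wulff shape $\{\xi:\langle\xi,\cdot\rangle\le F\}$ fill the interval $(-F(-e_1),F(e_1))$. Choose an interior point $\xi$ with $\xi_1=-\omega_0$. Then $\tilde F=F-\langle\xi,\cdot\rangle$ is a smooth elliptic integrand with the same equation \eqref{AMSE}. Condition \eqref{FB} for $\tilde F$ reads $\langle Df(Du),e_1\rangle=\omega_0$. Apply Theorem \ref{Thm:graphs} to $\tilde F$.
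\end{proof}

\end{document}
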